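\documentclass{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\RR{\mathbb R}\def\pa{\partial}\def\na{\nabla}\def\eps{\varepsilon}
\def\bO{\bar\Omega}\def\dO{\partial\Omega}\def\supp{\operatorname{supp}}
\def\cF{\mathcal F}\def\cN{\mathcal N}\def\cL{\mathcal L}\def\cD{\mathcal D}
\def\st{\mathsf t}\def\sF{\mathsf F}\def\sa{\mathsf a}\def\su{\mathsf u}
\def\sD{\mathsf D}\def\se{\mathsf e}\def\sS{\mathsf s}\def\sv{\mathsf v}\def\sC{\mathsf c}

\title{The Vlasov--Poisson system in bounded domains\\ without flatness at the grazing set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the three-dimensional Vlasov--Poisson system with specular reflection, for bounded and compactly supported data. In a convex $C^4$ domain with a negative Neumann datum, we prove global well-posedness with no flatness assumption at the grazing set. The sign condition is sharp: uniqueness fails in a smooth convex domain for a Neumann datum that vanishes at one point. In any $C^{2,1}$ domain, with Dirichlet or Neumann conditions, velocities grow at most quadratically and uniqueness holds for generic data.
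\end{abstract}

\section{Introduction}

The subject of this paper is the well-posedness of the Vlasov--Poisson system in a container with reflecting walls. The system models the electrons of a dilute plasma on time scales over which collisions and the motion of the ions can be neglected. Their distribution $f(t,x,v)\ge0$ solves
\begin{equation}\label{VP}
\pa_tf+v\cdot\na_xf+E\cdot\na_vf=0,\qquad E=-\na U,\qquad -\Delta U=\rho=\int f\,dv,\qquad f|_{t=0}=f_0 .
\end{equation}
Here $x$ ranges over a bounded connected domain $\Omega\subset\RR^3$ of class $C^{2,1}$, with outward normal $\nu$. We call a function $g(x,v)$ \emph{specular} if $g(x,v)=g(x,\mathcal R_xv)$ for $x\in\dO$, where $\mathcal R_xv=v-2(v\cdot\nu)\nu$, and we require $f(t)$ to be specular. The potential satisfies either the Dirichlet condition $U=0$ on $\dO$, or the Neumann condition
\[
\pa_\nu U=h\ \text{ on }\dO,\qquad h\in C^{1,1}(\dO),\qquad \int_{\dO}h=-1 .
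\]
The dynamics degenerates on the grazing set $\gamma_0=\{(x,v):x\in\dO,\ v\cdot\nu(x)=0\}$.

In the whole space, global classical solutions go back to Pfaffelmoser, Schaeffer, and Lions and Perthame \cite{Pf,Sch,LP}. Loeper \cite{Loe} proved that a bounded density $\rho$ is enough for uniqueness. Non-uniqueness outside his class has been studied recently in \cite{Iac,Sharp}.

A wall can create singularities \cite{Guo95}. Global classical solutions were obtained in a half-space in \cite{Guo94,HV09}, and in convex $C^5$ domains in \cite{HV10,HJV}. Cesbron and Iacobelli \cite{CI} reached uniformly convex $C^{2,1}$ domains, and also treated the ionic model. Recently Wu \cite{Wu} propagated velocity moments in $C^3$ domains, convex or not. He deduced global classical solvability of the Dirichlet problem in convex $C^3$ domains for the data of \cite{CI}. For Lagrangian solutions in general domains, without uniqueness, see \cite{FR}.

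The uniqueness theorems in \cite{HV10,HJV,CI,Wu} all assume that $f_0$ is \emph{flat}, that is, constant near $\gamma_0$. For compactly supported data this means $\supp f_0\cap\gamma_0=\emptyset$, so no particle may slide along the wall. We ask whether this hypothesis is needed, and whether Loeper's theorem survives in a bounded domain.

\section{Main results}

We consider data in the set
\[
\cD=\cD(M,R)=\Big\{f_0:\ 0\le f_0\le M\mathbf 1_{|v|\le R},\ \iint f_0=1\Big\},
\]
where $M,R$ are arbitrary with $M|\Omega||B_R|>1$. A \emph{solution} on $[0,T]$ is a bounded, weakly continuous $f\ge0$, with bounded support in $v$, such that
\[
\iint f\psi\,\Big|_0^t=\int_0^t\!\!\iint f\,(\pa_t\psi+v\cdot\na_x\psi+E\cdot\na_v\psi)
\]
for every $t\le T$ and every specular $\psi\in C^1$. A global solution is one on every $[0,T]$. We call $f_0\in C^1$ \emph{compatible} if $f_0$ and $v\cdot\na_xf_0+E(0,x)\cdot\na_vf_0$ are specular. This is necessary for a $C^1$ solution to exist.

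\begin{theorem}\label{convex}
Let $\Omega$ be convex and $f_0\in\cD$. Assume one of the following.
\begin{itemize}
\item[(N)] $\Omega$ is $C^4$, and the Neumann condition holds with $h\in C^2$, $h<0$.
\item[(F)] $\supp f_0\cap\gamma_0=\emptyset$, and either the Dirichlet condition holds, or the Neumann condition with $h<0$.
\end{itemize}
Then \eqref{VP} has a unique global solution.

If moreover $f_0\in C^{1,\mu}$, $0<\mu<1$, is compatible, then for each $T$ there is $\mu'>0$ such that $E\in L^\infty(0,T;C^{1,\mu'}(\bO))$ and $f$ is locally $C^{1,\mu'}$ on $[0,T]\times((\bO\times\RR^3)\setminus\gamma_0)$. Under (F), $f\in C^{1,\mu}([0,T]\times\bO\times\RR^3)$.
\end{theorem}

Case (N) is the main positive result. It needs neither flatness nor uniform convexity, and uniqueness needs no regularity of $f_0$. Case (F) is a smaller step beyond \cite{CI,Wu}: it covers all convex $C^{2,1}$ domains, both boundary conditions, and bounded data.

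One might expect uniqueness in every smooth convex domain whenever $h\le0$. This is false.

\begin{theorem}\label{nonuniq}
There exist a convex $C^\infty$ domain, a Neumann datum $h\in C^\infty(\dO)$ that is negative except at one point, and a continuous $f_0$ in some $\cD(M,R)$, for which \eqref{VP} has two global solutions that differ on every interval $[0,T]$. The support of $f_0$ meets $\dO\times\RR^3$ in only one point.
\end{theorem}

Thus Loeper's theorem fails in smooth bounded domains. Such data are nevertheless exceptional.

\begin{theorem}\label{general}
Let $\Omega$ be any bounded $C^{2,1}$ domain, with either boundary condition. Every $f_0\in\cD$ launches a global solution, and every solution is supported in $|v|\le C(1+t)^2$, with $C=C(\Omega,h,M,R)$. The solution is unique for all $f_0$ in a dense $G_\delta$ subset of $(\cD,\|\cdot\|_{L^1})$.
\end{theorem}

The estimates of \cite{Wu} already give a velocity bound of exponential type without convexity. The new points here are the polynomial rate and the generic uniqueness.

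\begin{theorem}\label{ionic}
Theorems \ref{convex} and \ref{general} also hold for the ionic system, in which $\Delta U=e^U-1-\rho$ and the normalisation of $h$ is replaced by $\int_{\dO}h>-1-|\Omega|$.
\end{theorem}

We do not decide whether uniqueness holds for \emph{all} non-flat data under the Dirichlet condition, nor whether $C^4$ is the least regularity needed in (N).

The key to case (N) is Lemma \ref{variation}, a stability estimate for trajectories that is uniform up to $\gamma_0$. Derivative bounds of this kind were proved in strictly convex domains by Guo, Kim, Tonon and Trescases \cite{GKTT}, and for $C^2$ external fields by Cao \cite{Cao}. Our estimate uses only one derivative of the field, and its growth rate is linear in that derivative. It therefore applies to log-Lipschitz fields. Theorem \ref{nonuniq} comes from an infinite chain of grazing beams, each of which amplifies the field of the next smaller one. The amplifier is a version of the horseshoe of a bouncing ball \cite{Hol}. Irregular grazing behaviour in convex billiards goes back to Halpern \cite{Hal}.

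Section \ref{s:traj} studies trajectories in a given field. Section \ref{s:VP} proves Theorems \ref{convex} and \ref{general}, Section \ref{s:non} proves Theorem \ref{nonuniq}, and Section \ref{s:ion} treats the ionic system.

\section{Velocity Lemma and stability of the trajectories}\label{s:traj}

Let $\omega(s)=s\log(e+1/s)$. Let $\cF(\Lambda)$ be the compact convex set of fields on $[0,T]\times\bO$ that are bounded by $\Lambda$ and have modulus of continuity $\Lambda\omega$ in $(t,x)$. In this section initial speeds are at most $R$, and constants may depend on $\Omega,h,T,R,\Lambda$.

For $0<\eps<1$ and $L=\log(e+1/\eps)$ we have $\omega(s)\le L(s+\eps)$. Extending $F\in\cF(\Lambda)$ to $\RR^4$ and mollifying gives $C^1$ fields $F_\eps\in\cF(C\Lambda)$ with
\[
|F_\eps-F|\le C\eps L,\qquad|\na_{t,x}F_\eps|\le CL .
\]
If $F\cdot\nu=-h$, we preserve this identity by subtracting $(F_\eps\cdot\nu+h)\nu$, extended constantly along normals and cut off. The bounds persist.

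A trajectory $\Phi^F_tz=(X(t),V(t))$ from $z=(x,v)$ solves $\dot X=V$, $\dot V=F(t,X)$ and reflects specularly. Fix $\xi\in C^{2,1}(\bO)$, positive in $\Omega$ and equal to the distance to $\dO$ near $\dO$. Set
\[
\eta=v\cdot\na\xi,\qquad r=(\xi+\eta^2)^{1/2}.
\]
The function $r$ is specular and vanishes exactly on $\gamma_0$. Between reflections $\dot\xi=\eta$ and $|\dot\eta|\le C$, so
\begin{equation}\label{rlip}
|\dot r|\le C .
\end{equation}
While $r\ge\lambda$, reflections are transversal and at least $c\lambda$ apart in time. By Osgood's criterion, the trajectory is therefore uniquely defined until $r$ tends to $0$. Let $m_F(z)$ be the infimum of $r$ along it for $t\le T$. We call the trajectory \emph{regular} if $m_F(z)>0$.

\begin{lemma}\label{flow}
(a) The function $m_F(z)$ is continuous in $(F,z)$. Where it is positive, so are $X$, the reflection times, and $V(t)$ at all other times.

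(b) We have $|\{z:|v|\le R,\ m_F(z)<\lambda\}|\le C\lambda^2$, and $\Phi_t^F$ is an almost everywhere defined, measure-preserving bijection.
\end{lemma}

\begin{proof}
While $r>0$, a trajectory consists of finitely many solutions of an ODE with uniqueness, joined by transversal reflections. This gives (a) when $m_F(z)>0$. When $m_F(z)=0$, apply the same argument up to a time at which $r$ is arbitrarily small.

For $C^1$ fields, Liouville's theorem holds along regular trajectories. If $m_F(z)<\lambda$ and $r(z)>2\lambda$, then by \eqref{rlip} the trajectory spends a time $c\lambda$ in $\{\lambda\le r\le2\lambda\}$. For bounded speeds $\{r\le2\lambda\}$ has measure $O(\lambda^3)$, which gives the estimate. It passes from $F_\eps$ to $F$ by (a) and Fatou's lemma. So does the bound $|\{\xi(X(t))<\delta\}|\le C\delta$. Hence $\Phi_t^{F_\eps}\to\Phi^F_t$ almost everywhere, and likewise for the backward flows. This proves (b).
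\end{proof}

The next lemma is a form of the Velocity Lemma of \cite{Guo94,CI}, with a logarithmic loss as in \cite{HJV}.

\begin{lemma}[Velocity Lemma]\label{velocity}
Let $\Omega$ be convex, $F\in\cF(\Lambda)$, and $F\cdot\nu\ge a_0>0$ on $\dO$. There are $c,\kappa>0$ such that $r(t)\ge c\,r(s)^\kappa$ along every trajectory, for all $s,t\in[0,T]$.
\end{lemma}

\begin{proof}
It suffices to prove $r(s)^2\le Cr(t)$ for $|s-t|\le\tau$, with $\tau$ fixed, and to iterate. By \eqref{rlip} we may assume that the trajectory stays near $\dO$. There $\xi$ is concave, so
\[
A(t):=-\dot\eta=-\na^2\xi(V,V)-F\cdot\na\xi\ge a_0/2 .
\]
Since $\na^2\xi\,\na\xi=0$, the function $A$ does not jump at reflections, and it has modulus $C\omega$. Mollify it at scale $\eps$ and put $\alpha=\eta^2+2A_\eps\xi$, which is comparable to $r^2$. Then
\[
|\dot\alpha|\le2|\eta||A_\eps-A|+2|\dot A_\eps|\xi\le CL(\alpha+\eps^2).
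\]
Taking $\eps=r(t)$ gives $r(s)^2\le Cr(t)^{2-C\tau}$.
\end{proof}

\begin{lemma}\label{variation}
Let $F^0,F^1\in\cF(\Lambda)$ be $C^1$ with $|\na_{t,x}F^i|\le L$, where $L\ge1$, and put $\phi(t)=\|F^1(t)-F^0(t)\|_\infty$. Consider the trajectories of $(1-\sigma)F^0+\sigma F^1$ from a $C^1$ curve of points $z^\sigma$. Assume that $r\ge\lambda$ along them, and write a prime for $\pa_\sigma$. Away from reflection times,
\begin{equation}\label{var1}
|X'|+|V'|\le C_\lambda\Big(e^{CLt}|z'|+\int_0^te^{CL(t-s)}\phi(s)\,ds\Big),
\end{equation}
with $C$ independent of $\lambda$ and $L$. If (N) holds and $F^i\cdot\nu=-h$, then one can take $C_\lambda=C\lambda^{-2}$, and for $z'=0$
\begin{equation}\label{var2}
|X'|\le C\int_0^te^{CL(t-s)}\phi(s)\,ds .
\end{equation}
\end{lemma}

\begin{proof}
There are at most $C/\lambda$ reflections. Differentiating the reflection law shows that each multiplies $(X',V')$ by a matrix of norm at most $C/\lambda$. Gr\"onwall's lemma between reflections gives \eqref{var1}.

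Assume (N). Near the wall use normal coordinates $x=x_\parallel(y)-\xi\nu(y)$. Put $p_i=v\cdot\pa_{y_i}x$ and $w=(y,p)$. If $\mathcal K(y,\xi,p)$ is the tangential kinetic energy, then $\dot y=\pa_p\mathcal K$, $\dot p=-\pa_y\mathcal K+F\cdot\pa_yx$ and $\dot\eta=-\pa_\xi\mathcal K-F\cdot\nu$. So the equations have the form
\[
\dot w=B(t,w,\xi),\qquad\dot\xi=\eta,\qquad\dot\eta=-A(t,w,\xi),
\]
where $A,B$ are bounded and have derivatives $O(L)$. A reflection only reverses $\eta$. With $\mathrm{II}\ge0$ the second fundamental form,
\[
A(t,w,0)=a(w):=\mathrm{II}(v,v)-h\ge\min(-h)>0 .
\]
This function is $C^2$ and \emph{does not depend on the field}. Along a trajectory $\dot a=\na a\cdot B$ is continuous and bounded, and $|\ddot a|\le CL$. Also $|A-a|\le CL\xi$. Hence $\alpha=\eta^2+2a\xi$, which is comparable to $r^2$, satisfies $|\dot\alpha|\le CL\alpha$.

Define
\[
\se=\eta\eta'+a\xi',\qquad\sS=\eta\xi'-2\xi\eta',\qquad\cN=|w'|+\frac{|\se|+|\sS|}{\sqrt\alpha}.
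\]
These quantities are continuous at a reflection time $t_*$. For $w'$ this holds because $\dot w$ is continuous. On either side of $t_*$ we have $\xi'=-\eta t_*'$. Therefore $\sS=-\eta^2t_*'$, and $\se$ is the total $\sigma$-derivative of $\eta(t_*)^2/2$. Neither depends on the side.

The identities $\alpha\xi'=\eta\sS+2\xi\se$ and $\alpha\eta'=\eta\se-a\sS$ give $|\xi'|\le C\cN$ and $|\eta'|\le C\cN/\sqrt\alpha$. Since $A,B$ do not depend on $\eta$, we get $|\dot w'|+|\dot\eta'|\le C\mathcal M$, where $\mathcal M=L\cN+\phi$. Then
\begin{align*}
\dot\sS&=-\se+(a-A)\xi'-2\xi\dot\eta'=O(\sqrt\alpha\,\mathcal M),\\
\dot\se&=(a-A)\eta'+\eta\dot\eta'+\dot a\xi'=\dot a\,\frac{\eta\,\sS}{\alpha}+O(\sqrt\alpha\,\mathcal M).
\end{align*}
Only the term $\dot a\eta\sS/\alpha$ is too large, and it is a time derivative up to acceptable errors. Indeed, $\xi/\alpha$ is bounded and $\frac d{dt}(\xi/\alpha)=\eta/\alpha+O(L)$. Thus $\tilde\se=\se-\dot a\,\xi\sS/\alpha$ has derivative $O(\sqrt\alpha\,\mathcal M)$. Replacing $\se$ by $\tilde\se$ in $\cN$ gives a quantity $\tilde\cN$, comparable to $\cN$ uniformly in $L$, with
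\[
\frac d{dt}\tilde\cN\le C(L\tilde\cN+\phi).
\]
Away from the wall, $\cN=|X'|+|V'|$ satisfies the same inequality.

Cut $[0,T]$ into a bounded number of intervals, on each of which the trajectory stays in one chart or away from the wall. The definitions of $\cN$ are comparable at the junctions, because $\xi,\eta,a$ are intrinsic and a change of chart acts on $w$ alone. Finally $\cN(0)\le C|z'|/\lambda$, $|X'|\le C\cN$ and $|V'|\le C\cN/\lambda$. The claims follow.
\end{proof}

If $g$ is Lipschitz and specular, for instance a coordinate of $x$, then $g(X(t),V(t))$ does not jump when a reflection time crosses $t$. So these estimates can be integrated in $\sigma$. Fix $\tau>0$, independent of $\lambda$, so that the factor $e^{CL\tau}$ is $O(\eps^{-1/4})$ for fields mollified at scale $\eps$. Compare $F_{2^{-j}\eps}$ with $F_{2^{-j-1}\eps}$, sum over $j$, and use Lemma \ref{flow}(a). For $t\le\tau$ we obtain
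\begin{equation}\label{approx}
|g(\Phi^F_tz)-g(\Phi_t^{F_\eps}z)|\le CC_\lambda\operatorname{Lip}(g)\,\eps^{1/2},
\end{equation}
provided $r\ge\lambda$ on the trajectories involved. Under (N), the positions differ by at most $C\eps^{1/2}$, whatever $\lambda$ is. All statements of this section also hold backwards in time.

\section{The Vlasov--Poisson system}\label{s:VP}

\subsection{The field and the linear problem}

Let $G$ be the Dirichlet Green function, or the symmetric Neumann function with $-\Delta_xG=\delta_y-1/|\Omega|$ and $\pa_\nu G=0$. Then $U=\int G(\cdot,y)\rho(y)\,dy+U_h$. Here $U_h=0$ in the Dirichlet case, and otherwise $\pa_\nu U_h=h$ with $\Delta U_h$ constant. The bound $|G|\le C/|x-y|$ \cite{GW,CK} and Schauder estimates in each variable \cite{GT} give
\begin{equation}\label{green}
|\na_x^i\na_y^jG(x,y)|\le C|x-y|^{-1-i-j}
\end{equation}
for $i+j\le2$, and for all $i,j$ if $\Omega$ is smooth.

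\begin{lemma}\label{field}
(a) If $\rho+|j|\le B$ and $\pa_t\rho+\operatorname{div}j=0$ with zero flux through $\dO$, then $\int\na_xG\,\rho\,dy\in\cF(CB)$.

(b) If two maps $X,\tilde X$ with $|X-\tilde X|\le\delta$ push a measure forward to densities bounded by $B$, then the fields of these densities differ by at most $CB\omega(\delta)$.
\end{lemma}

\begin{proof}
Cut $\na_xG$ off smoothly at $|x-y|\sim\delta$. The part removed contributes $O(B\delta)$. The rest has gradient $O((\delta+|x-y|)^{-3})$, whose integral is $O(\log(e+1/\delta))$. The mean value theorem gives (b) and the modulus in $x$. Testing the continuity equation against the truncated kernel gives the modulus in $t$.
\end{proof}

\begin{lemma}\label{lagr}
Every solution satisfies $E\in\cF(\Lambda)$ for some $\Lambda$, and $f(t)=f_0\circ(\Phi^E_t)^{-1}$.
\end{lemma}

\begin{proof}
The first claim is Lemma \ref{field}(a). For the second, it suffices to consider $t\le\tau$ and to iterate. Let $\psi\in C_c^1(\Omega\times\RR^3)$ be supported on points whose backward trajectory from time $t$ is regular. These points form an open set of full measure. Let $\psi_\eps$ be the backward transport of $\psi$ by $E_\eps$. For small $\eps$ it is $C^1$ and specular, and $|\na\psi_\eps|\le C_\psi\eps^{-1/4}$ by \eqref{var1}. Hence
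\[
\iint f(t)\psi-\iint f_0\psi_\eps(0)=\int_0^t\!\!\iint f\,(E-E_\eps)\cdot\na_v\psi_\eps\longrightarrow0 ,
\]
which proves the claim.
\end{proof}

Conversely, if $f_0$ transported by $F$ generates the field $F$, then it is a solution.

\subsection{Global bound on $Q(t)$}

Let $Q(t)$ be the supremum of the speeds reached up to time $t$ by regular trajectories of $E$ that start with $|v|\le R$.

\begin{prop}\label{Qbound}
Every solution with $f_0\in\cD$ satisfies $Q(t)\le C(1+t)^2$ and $\|E(t)\|_\infty\le C(1+Q(t))^{4/3}$, where $C=C(\Omega,h,M,R)$.
\end{prop}

We split phase space as in \cite{Pf,Sch}. The comparison with straight lines is replaced by a convexity inequality of Morawetz type, which only sees the total variation of the velocities.

\begin{proof}
The potential $U(t)$ maximises $\int\rho(t)\varphi-\frac12\int|\na\varphi|^2+\int_{\dO}h\varphi$ over $H^1$, or over $H_0^1$ in the Dirichlet case. Let $\mathcal W(t)\ge0$ be the maximum. Then $\mathcal W(t)-\mathcal W(s)$ lies between $\int U(s)(\rho(t)-\rho(s))$ and $\int U(t)(\rho(t)-\rho(s))$. Hence $\dot{\mathcal W}=-\iint E\cdot vf$, and $\mathcal W+\frac12\iint|v|^2f$ is conserved. So $\iint|v|^2f\le C$ and $\|\rho\|_{5/3}\le C$. The interpolation inequality
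\begin{equation}\label{interp}
\int\frac{\varrho(y)}{|x-y|^2}\,dy\le C\|\varrho\|_{5/3}^{5/9}\|\varrho\|_\infty^{4/9}
\end{equation}
then gives the bound on $E$.

Suppose $Q=Q(t)$ is large, and let $I=[(t-1/Q)_+,t]$. On $I$ each speed varies by at most $C_1Q^{1/3}$. At a reflection, $\eta$ jumps \emph{upwards} by exactly the size of the jump of $V$. Between reflections $|\dot\eta|\le CQ^2$. Since $|\eta|\le CQ$, the total variation of $V$ on $I$ is at most $CQ$.

Let $D=X-\hat X$ be the difference of two trajectories. The map $D\mapsto D/(\eps+|D|)$ is bounded by $1$, and its Jacobian is symmetric and at least $\eps(\eps+|D|)^{-2}$. Differentiating $\dot D\cdot D/(\eps+|D|)$ therefore gives
\begin{equation}\label{pair}
\int_I\frac{|V-\hat V|^2}{(\eps+|X-\hat X|)^2}\,ds\le\frac{CQ}\eps .
\end{equation}

Fix a trajectory with $|\hat V|\ge Q/2$ on $I$. We estimate $\int_I\iint f(s,y,w)|y-\hat X(s)|^{-2}$ according to the size of $\min(|w|,|w-\hat V(s)|)$. Where this minimum is at most $4C_1Q^{1/3}$, the contribution is $O(Q^{4/9-1})$ by \eqref{interp}.

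Consider next the shell where the minimum lies in $[P,2P)$, with $P$ dyadic and $2C_1Q^{1/3}\le P\le Q$. The region $|y-\hat X|<\eps$ contributes $O(\eps P^3/Q)$. On the shell we have $|w||w-\hat V|\ge PQ/4$. Moreover $|w|$ is at most twice the speed of the same particle at time $t$. By \eqref{pair}, the region $|y-\hat X|\ge\eps$ thus contributes at most
\[
\frac C{P^2Q^2}\cdot\frac Q\eps\iint|v|^2f(t)\le\frac C{\eps P^2Q}.
\]
Choose $\eps=P^{-5/2}$ and sum over $P$. We get $\int_I|E(s,\hat X)|\,ds\le CQ^{-1/2}$.

It follows that $Q(t)\le Q((t-1/Q)_+)+CQ^{-1/2}$. So $\sqrt Q$ gains at most $C/Q$ in a time $1/Q$. Iterating backwards gives $\sqrt{Q(t)}\le C(1+t)$.
\end{proof}

\subsection{Uniqueness}

\begin{prop}\label{unique}
Let $f^1,f^2$ be solutions on $[0,T]$ with the same datum. They coincide if (N) holds and $\Omega$ is convex. They also coincide, in any domain, if $\supp f^1(t)\cap\gamma_0=\emptyset$ for all $t$.
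\end{prop}

\begin{proof}
We may restart at the last time up to which the solutions agree, so a short time interval suffices. In the second case, \eqref{rlip} gives $r\ge\lambda>0$ for a short time on all trajectories from $\supp f_0$, for all the fields used below. In the first case, all trajectories from outside $\gamma_0$ are regular by Lemma \ref{velocity}.

Let $D(t)$ be the essential supremum of $|X^1(t)-X^2(t)|$ over $\{f_0>0\}$. By Lemma \ref{field}(b), $\|E^1_\eps-E^2_\eps\|_\infty\le CL(D+\eps)$. Apply \eqref{var1} or \eqref{var2} to $E^1_\eps,E^2_\eps$, and then \eqref{approx}. This gives
\[
D(t)\le C\eps^{1/2}+CL\int_0^te^{CL(t-s)}D(s)\,ds .
\]
Hence $D(t)\le C\eps^{1/2}e^{C'Lt}$, which tends to $0$ with $\eps$ when $C't<1/2$.
\end{proof}

\subsection{Proof of Theorem \ref{general}}

Fix $T$. Let $\mathcal E[F,g]$ be the field generated by $g\in\cD$ transported by $F$. By Lemmas \ref{flow} and \ref{field}, $\mathcal E$ is continuous from $\cF(\Lambda)\times\cD$ to the uniform topology.

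Let $\Lambda_0$ be the bound on $E$ over $[0,T]$ given by Proposition \ref{Qbound}. Let $\Pi$ be the projection of $\RR^3$ onto the ball of radius $\Lambda_0+1$. For $\Lambda$ large, $\Pi\mathcal E[\cdot,g]$ maps $\mathcal C=\{F\in\cF(\Lambda):|F|\le\Lambda_0+1\}$ into itself, for every $g\in\cD$. So for any continuous map $F\mapsto g(F)\in\cD$, Schauder's theorem gives $F=\Pi\mathcal E[F,g(F)]$. As long as $\Pi$ is inactive, this is a solution, and then $|F|\le\Lambda_0$. By continuity in time, $\Pi$ is never active. Taking $g(F)=f_0$ proves existence on $[0,T]$, and concatenation gives a global solution.

Next we show that data with a unique solution on $[0,T]$ are dense. It is enough to approximate those $f_0\in\cD$ with $\|f_0\|_\infty<M$. Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
\[
g(F)=\frac{f_0\,\chi(m_F/\lambda)}{\iint f_0\,\chi(m_F/\lambda)} .
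\]
By Lemma \ref{flow}, for small $\lambda$ this map is continuous from $\mathcal C$ to $\cD$, and $\|g(F)-f_0\|_1\le C\lambda^2$. The solution given by its fixed point is supported in $\{r\ge\lambda\}$. It is unique by Proposition \ref{unique}.

Consider the data admitting two solutions on $[0,T]$ with $\|E^1-E^2\|_\infty\ge1/j$. They form a closed set, since $\mathcal C$ is compact and $\mathcal E$ is continuous. We have just shown that this set has empty interior. Baire's theorem, applied over $j,T\in\mathbb N$, completes the proof.\qed

\subsection{Proof of Theorem \ref{convex}}

A global solution exists by Theorem \ref{general}. On $[0,T]\times\dO$ we have $E\cdot\nu\ge a_0>0$, by assumption on $h$ or by Hopf's lemma and compactness. Under (F), Lemma \ref{velocity} keeps $\supp f(t)$ away from $\gamma_0$. In both cases uniqueness follows from Proposition \ref{unique}.

Let $f_0\in C^{1,\mu}$ be compatible. We first show that $\rho$ is H\"older continuous. Split $[0,T]$ into intervals $I_1,\dots,I_J$ of length at most $\tau$. Let $\tilde f$ be the transport of $f_0$ by the field equal to $E_{\eps_j}$ on $I_j$, where $\eps_j=\eps^{2^j}$. If $r(z)\ge r_0$, Lemma \ref{velocity} keeps all backward trajectories from $(t,z)$ used below in $\{r\ge\lambda\}$, where $\lambda$ is a constant times a fixed power of $r_0$.

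Since $f_0$ is Lipschitz and specular, \eqref{var1} gives $|\na\tilde f(t,z)|\le CC_\lambda^J\eps^{-2^J}$. Now pass from $f$ to $\tilde f$ by changing the field on one interval at a time, starting with $I_1$. By \eqref{approx}, the $j$th change alters the value at $(t,z)$ by at most
\[
CC_\lambda^J\eps_j^{1/2}\prod_{i<j}\eps_i^{-1/4}\le CC^J_\lambda\eps^{1/2}.
\]
Optimising in $\eps$, we find $\gamma_1>0$ such that
\[
|f(t,z)-f(t,\tilde z)|\le CC_\lambda^J|z-\tilde z|^{\gamma_1}\qquad\text{if }[z,\tilde z]\subset\{r\ge r_0\}.
\]
Under (F), a fixed $r_0$ suffices. Under (N), $C_\lambda\le C\lambda^{-2}$, and we take $r_0$ to be a small power of $|x-\tilde x|$. The velocities excluded by the condition on the segment have measure $O(r_0)$. In both cases $\rho\in L^\infty_tC^\gamma_x$ for some $\gamma>0$. By Schauder estimates, $E\in L^\infty_tC^{1,\gamma}_x$.

Extend $E$ beyond $[0,T]\times\bO$. Its flow $\Psi_{s,t}$ without reflections is $C^{1,\gamma}$ in all variables, and so are the times of transversal reflections. Hence $f$ is $C^{1,\mu'}$, with $\mu'=\min(\mu,\gamma)$, near every non-grazing point whose backward trajectory does not end on $\dO$ at time $0$.

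Near a point where it does, let $(t_*,x_*,v_*)$ be the time and state of this encounter with the wall. We take $v_*$ pointing inwards and use $\Psi$ to allow $t_*<0$. Then $f=f_0(\Psi_{0,t_*}(x_*,v_*))$ for $t_*\le0$, and $f=f_0(\Psi_{0,t_*}(x_*,\mathcal R_{x_*}v_*))$ for $t_*\ge0$. Compatibility says that these expressions and their $t_*$-derivatives agree at $t_*=0$. So $f$ is $C^{1,\mu'}$ there too. Under (F), $\rho$ is now Lipschitz, and the argument can be repeated with $\gamma=\mu$.\qed

\section{Non-uniqueness}\label{s:non}

We build a wall with infinitely many polygonal pieces and send a thin beam along each. A small change in the field of beam $n+1$ deflects beam $n$. The deflection grows by a large factor at each rounded corner. Only a small part of the beam hits a corner at every reflection, but the number of possible itineraries doubles each time. This gain makes the change in the field of beam $n$ larger than the change that caused it.

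\subsection{The domain and the beams}

For large integers $n$ put
\[
p_n=1/n,\qquad K_n=2^{\sqrt n},\qquad\tau_n=2^{-n^2},\qquad\theta_n=2^{-n^3},\qquad\sigma_n=2^{-n^5}.
\]
Let $k_n$ be the largest integer with $(2K_n)^{k_n}\tau_n^2\sigma_{n+1}\le K_n^{-4}$, so that $k_n\sim n^{9/2}$. Let $T_n=k_n\tau_n$. We drop the index when it is $n$. In this section $\Gamma$ denotes any quantity bounded by $n^C$, with $C$ fixed, and $\eps$ denotes $\Gamma/K$. In particular $\Gamma\eps=O(\eps)$ and $k\eps=O(\eps)$.

Fix $\varphi\in C_c^\infty((-1.1,1.1))$ with $0\le\varphi\le1$, $\varphi=1$ on $[-0.9,0.9]$ and $\int\varphi=2$. Define $\beta_n$, vanishing for $s\le0$, and the function $b$ by
\[
\beta_n''(s)=K\sum_{1\le m\le(k+1/4)K}\varphi(K^2s-Km),\qquad b(x_1)=\sum_{n\ge n_1}\theta_n\tau_n\,\beta_n\Big(\frac{x_1-p_n}{\tau_n}\Big),
\]
with $n_1$ large. The function $b$ is convex. It is $C^\infty$ because $\theta$ is smaller than every power of $\tau$. Let $\Theta\not\equiv0$ be smooth, convex and zero on $(-\infty,1]$. Set
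\[
\Omega=\{x:\ b(x_1)-x_3+\Theta(|x|^2)<0\},\qquad h(x)=-c\exp(-e^{1/|x|}),
\]
with $c$ chosen so that $\int h=-1$. This domain is bounded, smooth and convex. Near the origin it is $\{x_3>b(x_1)\}$.

Let $P_n=(p_n,0,b(p_n))$, and consider the convex layer
\[
\cL_n=\bO\cap\{|x_1-p_n|\le2T_{n-1},\ |x_2|\le2T_{n-1},\ x_3\le b(p_n)+n^{10}\theta\tau_{n-1}\}.
\]
In $\cL_n$ the height above the wall is at most $\Gamma\theta\tau_{n-1}\le\eps\theta$. On its part of the wall $|h|+|\na h|\le\theta$. We use the scaled variables
\[
x=P_n+\tau(s,y,\theta\zeta),\qquad t=\tau\st,\qquad q=(s,y,\zeta),\qquad q_\parallel=(s,y),
\]
and write $q'=dq/d\st$. The wall becomes $\zeta=\beta(s)$, where $\beta$ is $\beta_n$ plus a linear function of slope $O(\Gamma\theta_{n+1}/\theta_n)$. Thus $0\le\beta''\le K$, and on $[0,k+\frac14]$ we have $\beta=s^2+O(\eps)$ and $\beta'=2s+O(\eps)$. For $s\ge k+\frac13$ the slope is a constant $\beta'_\infty=2k+\frac12+O(\eps)$.

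We call \emph{arcs} the intervals of radius $0.9K^{-2}$ centred at the points of $K^{-1}\mathbb Z$. On those that our trajectories can hit, $\beta''=K$. Their \emph{cores} are the concentric intervals of radius $0.7K^{-2}$.

We use the levels $n\ge n_0$ and times $t\le T_{n_0-1}$. A field is \emph{admissible} if $F\in\cF(\Lambda)$ and $F\cdot\nu=-h$. The constant $\Lambda$ is fixed in Section \ref{s:cascade}, and $n_0$ is then taken large. On the wall $F_3-b'F_1=h\sqrt{1+b'^2}$, so $|F_3|\le\Gamma\theta$ in $\cL_n$. The equations of motion become
\begin{equation}\label{scaled}
q''=\sF:=\tau(F_1,F_2,F_3/\theta),\qquad|\sF|\le\Gamma\tau .
\end{equation}
At a reflection, $q'$ jumps by
\begin{equation}\label{jump}
J=\mathsf J\,(-\theta^2\beta',0,1),\qquad\mathsf J=\frac{2(\beta's'-\zeta')}{1+\theta^2\beta'^2}.
\end{equation}

Let $\mathcal B_n$ be the box in which each coordinate of $(q,q')$ is within $4/K$ of $(\frac12,0,\frac12;1,0,1)$. Follow a trajectory from $\mathcal B_n$ in an admissible field, and put $Y=\zeta-s^2$. Between reflections $s'=1+O(\eps)$ and $Y''=-2+O(\eps)$. At a reflection $Y=O(\eps)$, and $Y'$ is reversed up to $O(\eps)$. So $Y'^2+4Y=1+O(\eps)$ up to the $k$th reflection.

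The $j$th reflection, $1\le j\le k$, thus occurs at time $j-\frac12+O(\eps)$ and at a position $s_j=j+O(\eps)$. It turns $\zeta'=2j-1+O(\eps)$ into $2j+1+O(\eps)$. After the $k$th, $\zeta'$ exceeds the largest slope of the wall by $\frac12+O(\eps)$. Put $\mathsf T=T_{n-1}/\tau\le\Gamma4^n$. Since $\tau\mathsf T\le\eps$, the trajectory stays in $\cL_n$ with no further reflection for $\st\le\mathsf T$.

\subsection{Amplification}

Consider two trajectories from $\mathcal B_n$, driven by two admissible fields. Write $\delta$ for the second minus the first, so that $\delta\sF(\st)$ is the difference of the forces along them. For $0\le j<k$ put
\[
\sa=|\delta q(j)|+|\delta q'(j)|+\sup_{[j,j+1]}|\delta\sF| ,
\]
and let $\sa_\parallel$ be the same quantity for the first two components. Finally let
\[
\Delta_j=A_3-(2j+1)A_1,\qquad A=\delta q(j)+\tfrac12\delta q'(j)+\int_j^{j+1/2}(j+\tfrac12-\st)\,\delta\sF\,d\st .
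\]

\begin{lemma}\label{bounce}
We have $\delta s_{j+1}=\Delta_j+O(\eps\sa)$ and $|\delta y'(j+1)|\le\sa_\parallel$. Moreover
\[
\sup_{[j,j+1]}|\delta q|\le\Gamma K\sa,\qquad\sup_{[j,j+1]}|\delta q_\parallel|+|\delta q_\parallel'(j+1)|\le3\sa_\parallel+\Gamma\theta^2K\sa .
\]
If the two values of $s_{j+1}$ lie in a common arc, then
\begin{gather*}
\delta\zeta'(j+1)=2K\Delta_j+O(\Gamma\sa),\qquad\delta\zeta(j+1)=K\Delta_j+O(\Gamma\sa),\\
\delta s'(j+1)=-(2j+3)\theta^2\delta\zeta'(j+1)+O(\sa_\parallel+\Gamma\theta^2\sa).
\end{gather*}
\end{lemma}

\begin{proof}
A star denotes the value on each trajectory just before its own reflection. Integrating \eqref{scaled} gives
\[
\delta q_*=A+\big((1,0,2j+1)+O(\eps)\big)\delta\st_*+O(\eps\sa).
\]
Both points lie on the wall, so $\delta\zeta_*=(2j+2+O(\eps))\delta s_*$. Eliminating $\delta\st_*$ gives $\delta s_*=\Delta_j+O(\eps\sa)$, and then $|\delta\st_*|+|\delta q'_*|\le\Gamma\sa$.

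Let $d=\delta[\beta'(s_*)]$. Then $|d|\le K|\delta s_*|$, and $d=K\delta s_*$ on a common arc. Since $\mathsf J=2+O(\eps)$, formula \eqref{jump} yields
\[
\delta J_3=2d+O(\Gamma\sa),\qquad\delta J_1=-\theta^2\big(2(2j+3)d+O(\Gamma\sa)\big).
\]
All the claims now follow by taking differences in
\[
q(\st)=q(j)+(\st-j)q'(j)+(\st-\st_*)_+J+\int_j^{\st}(\st-\st')\sF\,d\st'
\]
and in its derivative at $\st=j+1$.
\end{proof}

\begin{lemma}\label{amplify}
Consider a family of such pairs. Let $\sD(\st)$ be the supremum of $|\delta q|$ over the family and over $[0,\st]$. Suppose that, for some $\su>0$,
\[
|\delta q(0)|+|\delta q'(0)|\le\su,\qquad|\delta\sF(\st)|\le\Gamma\su+K^{-3}\sD(\st).
\]
Then $\sD(1)\le\Gamma K\su$. Suppose also that $\Delta_0=\sC\su$ with $|\sC|\le2$, where $\sC$ may depend on the pair, and put $\su_j=(2K)^j\su$.

If in each pair the first $j-1$ reflections lie in common arcs, then $\delta s_j=(\sC+O(\eps))\su_{j-1}$ and $\sD(j)\le\Gamma\su_j$. If the $j$th reflections do too, then $\delta\zeta'(j)$ and $2\delta\zeta(j)$ both equal $(\sC+O(\eps))\su_j$, and $|\delta q_\parallel(j)|+|\delta q'_\parallel(j)|\le\eps\su_j$.
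\end{lemma}

\begin{proof}
Assume inductively that $|\delta q(j)|+|\delta q'(j)|\le5\su_j$ for all pairs. By Lemma \ref{bounce},
\[
\sD(j+1)\le\max\big\{\sD(j),\ \Gamma K(\su_j+K^{-3}\sD(j+1))\big\}.
\]
So $\sD(j+1)\le\Gamma\su_{j+1}$ and $\sa\le\Gamma\su_j$. For $j\ge1$ we also get $|\delta\sF|\le\eps\su_j$ on $[j,j+1]$. Lemma \ref{bounce} then bounds the parallel components at time $j+1$ by $\Gamma\su_j=\eps\su_{j+1}$. On common arcs it gives $\Delta_{j+1}=2K\Delta_j+O(\eps\su_{j+1})$.

The constants here do not depend on $j$. Summing at most $k$ errors gives $\Delta_j=(\sC+O(\eps))\su_j$. The stated formulas and the inductive bound follow from Lemma \ref{bounce}.
\end{proof}

\subsection{The cascade}\label{s:cascade}

Let $\chi_n^0$ be a continuous cutoff supported in $\mathcal B_n$ and equal to $1$ on the concentric box of half the size. Let $\psi_n(s)$ be a continuous cutoff equal to $1$ on the cores and to $0$ at distance $0.8K^{-2}$ or more from $K^{-1}\mathbb Z$. Let $\mathbf e=(1,0,\theta\beta'_\infty)$, a tangent to the wall beyond the last corner. Given admissible fields $F^1,F^2$, define functions of the initial point $z$ by
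\[
\chi_n=\chi_n^0\prod_{j=1}^k\psi_n(s_j),\qquad W=\mathbf e\cdot(V^2-V^1)(T_n),\qquad f_n=\frac{\sigma_n\chi_n}{\max\big(\iint\chi_n|W|,\ \sigma_n\theta^{-10}\big)} .
\]
Here $s_j$ is computed with $F^1$, and $V^i$ with $F^i$. We have $0\le f_n\le\theta^{10}$, and $f_n$ depends continuously on $(F^1,F^2)$.

Fix a continuous probability density $g_*$ with compact support in $\Omega\times B_1$. Fix a smooth field $\sv_*$ tangent to $\dO$, with $\sv_*(0)=e_1$. For $N>n_0$ put
\[
f_0=\sum_{n_0\le n<N}f_n+\Big(1-\sum_{n_0\le n<N}\iint f_n\Big)g_* ,
\]
and consider the map
\begin{equation}\label{fp}
(F^1,F^2)\longmapsto\big(\mathcal E[F^1,f_0],\ \mathcal E[F^2,f_0]+\sigma_Nt\,\sv_*\big).
\end{equation}
If $\Lambda T_{n_0-1}\le1$, all speeds stay below $3$. By Lemma \ref{field}, the image is then admissible for a suitable fixed $\Lambda$. Schauder's theorem gives a fixed point $(E^1,E^2)$. All constants below are independent of $N$.

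Let $E^i_n$ be the field generated through $G$ by beam $n$. We treat the added term as level $N$, so $E^1_N=0$ and $E^2_N=\sigma_Nt\,\sv_*$. Write $E^i=E^i_{<n}+E^i_{\ge n}$, where $E^i_{<n}$ includes the contributions of $U_h$ and $g_*$. We count the particles of $g_*$ among the levels below $n$. By Lemma \ref{field},
\begin{equation}\label{rough}
E^i_{\ge n}\in\cF(C\theta^{10}).
\end{equation}

For $t\le T_{n-1}$, the particles of levels below $n$ are at distance at least $n^{-2}/4$ from $\cL_n$. By \eqref{green}, $E^1_{<n}$ is a gradient field with $C^2(\cL_n)$ norm at most $\Gamma$. Differentiate its boundary condition along the wall, using $|b''|\le\theta K/\tau$. This bounds the derivatives $\pa_1,\pa_2$ of its third component by $\Gamma\theta K/\tau$, first on the wall and then in $\cL_n$. By symmetry of the Hessian, $\pa_3$ of its first two components obeys the same bound. So the scaled force $\mathsf G$ of $E^1_{<n}$, evaluated at two points of $\cL_n$, satisfies
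\begin{equation}\label{lip}
|\delta\mathsf G_\parallel|\le\Gamma\tau K(|\delta q_\parallel|+\theta^2|\delta\zeta|),\qquad|\delta\mathsf G_3|\le\Gamma\tau K|\delta q| .
\end{equation}
We shall also use the inequality $\omega(d)\le\Gamma(d+\sigma_{n+1}^2)$.

\begin{lemma}\label{measure}
At the fixed point, $\iint\chi_n\,dx\,dv\ge\theta^3K^{-k}$.
\end{lemma}

\begin{proof}
Fix the five coordinates other than $\zeta(0)$ in the half-size box. Consider two trajectories of $E^1$ whose values of $\zeta(0)$ differ by $\ell>0$. By \eqref{rough} and \eqref{lip}, $|\delta\sF|\le K^{-3}(\sD+\sigma_{n+1}^2)$. So Lemma \ref{amplify} applies with $\su=\max(\ell,\sigma_{n+1}^2)$ and $\sC=\ell/\su+O(\eps)$.

Call an interval of values of $\zeta(0)$ a \emph{$j$-cylinder} if each of $s_1,\dots,s_j$ maps it into one core, and $s_j$ maps its endpoints to the endpoints of that core. A $1$-cylinder exists, since $s_1$ sweeps a length $(4+O(\eps))/K$.

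Apply Lemma \ref{amplify} to the endpoints of a $j$-cylinder of length $\ell$. Since $(2K)^k\sigma_{n+1}^2\ll K^{-2}$, we must have $\su=\ell$. Therefore
\[
\ell=(1.4+O(\eps))K^{-2}(2K)^{1-j},\qquad|\delta s_{j+1}|=(2.8+O(\eps))/K\quad\text{if }j<k.
\]
Thus $s_{j+1}$ sweeps two whole cores. By continuity, the cylinder contains two disjoint $(j+1)$-cylinders.

We obtain $2^{k-1}$ disjoint $k$-cylinders, of total length at least $K^{-k-1}$, on which $\chi_n=1$. Integrate in the other coordinates, using $dx\,dv=\tau^3\theta^2\,dq\,dq'$.
\end{proof}

Let $\Omega_n=\{x\in\bO:|x-P_n|\ge n^{-2}/4\}$ and $R_n(t)=\sup_{t'\le t}\|\delta E_{<n}(t')\|_\infty$. Put $\sv_N=\sv_*$. For $n<N$ put $\sv_n=\pm\na_x\pa_{y_1}G(\cdot,P_n)$, with a sign to be determined. Each $\sv_n$ is tangent to $\dO$, and
\begin{equation}\label{dipole}
\|\sv_n\|_{C^1(\Omega_n)}\le\Gamma,\qquad|e_1\cdot\sv_n(P_{n-1})|\ge\tfrac12 .
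\end{equation}
To see the lower bound for $n<N$, dilate about $P_n$ by the factor $1/d$, where $d=p_{n-1}-p_n$. By \eqref{green} and Liouville's theorem, the rescaled $G$ converges smoothly off the diagonal to the Neumann function of a half-space. Hence $|e_1\cdot\sv_n(P_{n-1})|\sim1/(\pi d^3)$.

\begin{prop}\label{cascade}
For $n_0\le n\le N$ and a suitable choice of signs,
\begin{equation}\label{signal}
\|\delta E_n(t)-\sigma_nt\,\sv_n\|_{C^1(\Omega_n)}\le K^{-1/2}\sigma_n\tau_{n-1}+R_n(t)\qquad\text{for }t\le T_{n-1}.
\end{equation}
For $n<N$ we also have $\iint f_n\le\sigma_n\theta^{-3}$ and $|\delta E(\tau_n/2,P_n)|\ge\sigma_{n+1}\tau_n/5$.
\end{prop}

\begin{proof}
We argue by downward induction. The case $n=N$ is trivial. Assume the statement for the levels above $n$, and put $S=\sigma_{n+1}\tau$.

\medskip\noindent\emph{Step 1: the force on beam $n$.} Let $t\le T_n$. Consider the pairs of trajectories of $E^1$ and $E^2$ that start from a common point of $\{\chi_n>0\}$, and define $\sD$ for this family. Let $D_<(t)$ be the largest value of $|X^2-X^1|$ up to time $t$ among the particles of levels below $n$. By Lemma \ref{field}(b),
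\[
\|\delta E_n\|_\infty\le\Gamma\theta^{10}(\sD+\sigma_{n+1}^2),\qquad R_{n+1}\le\Gamma(D_<+\theta^{10}\sD+\sigma_{n+1}^2).
\]

The levels above $n$ stay at distance $n^{-2}/4$ or more from $\cL_n$ and from the levels below $n$. In those places, the mass bounds and \eqref{green} show that the levels $n+2$ and higher produce a field of $C^1$ norm at most $\theta S$. Level $n+1$ is described by \eqref{signal}.

The particles of levels below $n$ have not yet reached the wall. Integrating their equations twice gives $D_<\le\Gamma\tau^2(D_<+\theta^{10}\sD+S)$, and the first term can be absorbed. Also $\|\delta E_{<n}\|_{C^1(\cL_n)}\le\Gamma D_<$ by \eqref{green}. Altogether,
\begin{equation}\label{input}
\delta E-\delta E_n=\sigma_{n+1}t\,\sv_{n+1}+O\big(K^{-1/2}S+\Gamma\theta^{10}\sD\big)\qquad\text{in }C^1(\cL_n).
\end{equation}
The left side is tangent to the wall. So its third component is $b'$ times its first, up to $\eps\theta$ times its $C^1$ norm.

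Let $(g,g_2)$ be the first two components of $\sv_{n+1}(P_n)$, and put $\su=|g|\tau S/96$. Combining \eqref{input} with \eqref{rough} and \eqref{lip}, we get along each pair
\begin{equation}\label{force}
\delta\sF=\tau S\,\st\,\big(g,g_2,g\beta'(s)\big)+\delta\mathsf G+O\big(\Gamma K^{-1/2}\su+\theta^8\sD\big).
\end{equation}

\medskip\noindent\emph{Step 2: amplification.} By \eqref{force}, the first hypotheses of Lemma \ref{amplify} hold, so $\sD(1)\le\Gamma K\su$. With \eqref{input} and \eqref{dipole}, this gives the lower bound on $|\delta E(\tau/2,P_n)|$.

On $[0,\frac12]$ we have $\beta'(s)-1=2\st+O(\eps)$, and $\int_0^{1/2}(\frac12-\st)\,2\st^2\,d\st=\frac1{96}$. Hence $\Delta_0=\sC\su$ with $\sC=\operatorname{sign}g+O(\Gamma K^{-1/2})$. From now on we use only that $\frac12\le|\sC|\le2$ and that $\sC$ has the same sign for all pairs. For this reason errors do not accumulate from one level to the next.

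By the choice of $k$, we have $K^{-6}\le\su_k\le\Gamma K^{-4}$. Lemma \ref{amplify} gives successively $|\delta s_j|\le3\su_{j-1}<0.1K^{-2}$. So all $k$ reflections lie in common arcs, and
\[
\delta\zeta'(k)=(\sC+O(\eps))\su_k,\qquad\sD(j)\le\Gamma\su_j .
\]

Let $H_j=\sup_{[0,j]}|\delta q_\parallel|+|\delta q_\parallel'(j)|$. By \eqref{lip} and \eqref{force}, on $[j,j+1]$ we have
\[
|\delta\sF_\parallel|\le\Gamma\tau KH_{j+1}+\Gamma\su+\eps\theta^2\su_{j+1}.
\]
Lemma \ref{bounce} gives $H_{j+1}\le5H_j+\Gamma\su+\Gamma\theta^2\su_{j+1}$, so $H_j\le\Gamma(5^j\su+\theta^2\su_j)$. Since $5^k\su\le\theta^3\su_{k-1}$, we get $H_k\le\Gamma\theta^2\su_k$, and $\sa_\parallel\le\eps\theta^2\su_k$ on $[k-1,k]$. The last formula of Lemma \ref{bounce} now yields
\begin{equation}\label{exit}
W=\delta s'(k)+\theta^2\beta_\infty'\delta\zeta'(k)=-\big(\tfrac\sC2+O(\eps)\big)\theta^2\su_k,\qquad|\delta y'(k)|\le\eps\theta^2\su_k .
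\end{equation}

In particular $W$ has a constant sign, and $|W|\ge\theta^2\su_k/5$. By Lemma \ref{measure},
\[
\iint\chi_n|W|\ge\theta^6\,2^k\sigma_{n+1}\ge\sigma_n\theta^{-10},
\]
because $k\sim n^{9/2}$ while $\log_2(\theta^{-16}\sigma_n/\sigma_{n+1})=O(n^4)$. This is where the doubling of itineraries is used. The definition of $f_n$ now gives
\begin{equation}\label{normal}
\iint f_nW=\pm\sigma_n,\qquad\theta^2\su_k\iint f_n\le5\sigma_n ,
\end{equation}
and the mass bound follows.

\medskip\noindent\emph{Step 3: the field of beam $n$.} Put $\|q\|_*=\theta^{-2}|q_\parallel|+|\zeta|$. For $k\le\st\le\mathsf T$ there are no reflections. By \eqref{rough} and \eqref{lip},
\[
\|\delta q''\|_*\le\Gamma\tau K\|\delta q\|_*+C\tau\theta^{-2}(\theta^{10}+R_n).
\]
Since $\Gamma\tau K\mathsf T^3\ll1$, integration gives
\[
\|\delta q(\st)-\st\,\delta q'(k)\|_*\le\Gamma\su_k+\theta^{-2}R_n .
\]
By Step 2 this also holds for $\st\le k$.

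For $x\in\Omega_n$, let $\phi(Y)$ be a component of $\na_xG(x,Y)$ or of $\na_x^2G(x,Y)$. Its $C^2(\cL_n)$ norm is at most $\Gamma$, and it satisfies the homogeneous Neumann condition. So $\pa_3\phi=b'\pa_1\phi+O(\Gamma\theta\tau_{n-1})$ in $\cL_n$. Moreover $\pa_1\phi=\pa_1\phi(P_n)+O(\eps)$ there.

For $\st\ge k$, the segment $[X^1,X^2]$ lies over the part of the wall where $b'=\theta\beta'_\infty$. For $\st\le k$, both $\phi(X^2)-\phi(X^1)$ and $tW$ are $O(\Gamma\tau\theta^2\su_k)$. Using \eqref{exit} and $\tau\le\tau_{n-1}/K$, we obtain for all $t\le T_{n-1}$
\[
\phi(X^2)-\phi(X^1)=\pa_1\phi(P_n)\,tW+O\big(\eps\theta^2\su_k\tau_{n-1}+\Gamma R_n\big).
\]
Integrate against $f_n$ and use \eqref{normal}. This proves \eqref{signal}, with the smaller error $\eps\sigma_n\tau_{n-1}+\theta R_n$.
\end{proof}

\subsection{Proof of Theorem \ref{nonuniq}}

Let $N\to\infty$. Along a subsequence, the fixed points of \eqref{fp} converge uniformly to admissible fields $E^1,E^2$. Each $f_n$ is continuous in the fields and $f_n\le\theta_n^{10}$. So the data converge uniformly to a continuous $f_0$. The boxes $\mathcal B_n$ lie in $\Omega\times\RR^3$ and accumulate only at $(0,e_1)$.

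The added term in \eqref{fp} tends to zero, so $E^i=\mathcal E[E^i,f_0]$ for $i=1,2$. We thus have two solutions with datum $f_0$, and they extend globally by Theorem \ref{general}. By Proposition \ref{cascade},
\[
|E^2-E^1|(\tau_n/2,P_n)\ge\sigma_{n+1}\tau_n/5\qquad\text{for every }n\ge n_0 .
\]
They therefore differ at arbitrarily small times.\qed

\section{The ionic Vlasov--Poisson system}\label{s:ion}

\begin{proof}[Proof of Theorem \ref{ionic}]
As in \cite{CI}, write $U=\bar U+\hat U$ with $\bar U=\int G\rho+U_h$. Then $\hat U$ has homogeneous boundary data and solves $\Delta\hat U=e^{\bar U+\hat U}-c_0$. Here $c_0=1$ in the Dirichlet case, and $c_0=1+(1+\int h)/|\Omega|>0$ in the Neumann case.

The constants $\log c_0\pm\|\bar U\|_\infty$ are super- and subsolutions, so $\hat U$ exists and lies between them. The comparison principle gives $\|\hat U^1-\hat U^2\|_\infty\le\|\bar U^1-\bar U^2\|_\infty$. Also $\|\bar U\|_\infty\le C(1+\|\rho\|_{5/3})$.

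Elliptic estimates now bound $\na\hat U$ in terms of $\|\rho\|_{5/3}$ alone. For bounded densities they bound $\hat U$ in $C^{2,\gamma}$ for every $\gamma<1$, and give
\[
\|\na\hat U^1-\na\hat U^2\|_\infty\le C\|\na\bar U^1-\na\bar U^2\|_\infty .
\]
Thus the conclusions of Lemma \ref{field} hold for the full field, with constants depending on the density bound.

In Proposition \ref{Qbound}, add $\int(\varphi-e^\varphi)$ to the functional defining $\mathcal W$. Then $\mathcal W\ge-|\Omega|$, the energy argument is unchanged, and $\hat U$ contributes only a bounded force. Finally, in the Dirichlet case $-\Delta U+cU=\rho$ with $c=(e^U-1)/U>0$, so Hopf's lemma still gives $E\cdot\nu>0$. Section \ref{s:VP} uses nothing else about the Poisson equation.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Cao} Y. Cao, \emph{Rarefied gas dynamics with external fields under specular reflection boundary condition}, arXiv:2006.13000.
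\bibitem{CI} L. Cesbron and M. Iacobelli, \emph{Global well-posedness of Vlasov--Poisson-type systems in bounded domains}, Anal. PDE 16 (2023); arXiv:2108.11209.
\bibitem{CK} J. Choi and S. Kim, \emph{Neumann functions for second order elliptic systems with measurable coefficients}, J. Differential Equations 254 (2013).
\bibitem{FR} X. Fern\'andez-Real, \emph{The Lagrangian structure of the Vlasov--Poisson system in domains with specular reflection}, Comm. Math. Phys. 364 (2018).
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.
\bibitem{GW} M. Gr\"uter and K.-O. Widman, \emph{The Green function for uniformly elliptic equations}, Manuscripta Math. 37 (1982).
\bibitem{Guo94} Y. Guo, \emph{Regularity for the Vlasov equations in a half space}, Indiana Univ. Math. J. 43 (1994).
\bibitem{Guo95} Y. Guo, \emph{Singular solutions of the Vlasov--Maxwell system on a half line}, Arch. Ration. Mech. Anal. 131 (1995).
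\bibitem{GKTT} Y. Guo, C. Kim, D. Tonon and A. Trescases, \emph{Regularity of the Boltzmann equation in convex domains}, Invent. Math. 207 (2017).
\bibitem{Hal} B. Halpern, \emph{Strange billiard tables}, Trans. Amer. Math. Soc. 232 (1977).
\bibitem{Hol} P. Holmes, \emph{The dynamics of repeated impacts with a sinusoidally vibrating table}, J. Sound Vibration 84 (1982).
\bibitem{HJV} H. J. Hwang, J. Jung and J. J. L. Vel\'azquez, \emph{On global existence of classical solutions for the Vlasov--Poisson system in convex bounded domains}, Discrete Contin. Dyn. Syst. 33 (2013).
\bibitem{HV09} H. J. Hwang and J. J. L. Vel\'azquez, \emph{On global existence for the Vlasov--Poisson system in a half space}, J. Differential Equations 247 (2009).
\bibitem{HV10} H. J. Hwang and J. J. L. Vel\'azquez, \emph{Global existence for the Vlasov--Poisson system in bounded domains}, Arch. Ration. Mech. Anal. 195 (2010).
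\bibitem{Iac} M. Iacobelli, \emph{Non-uniqueness for the forced one-dimensional Vlasov--Poisson equation}, arXiv:2610.31629.
\bibitem{LP} P.-L. Lions and B. Perthame, \emph{Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system}, Invent. Math. 105 (1991).
\bibitem{Loe} G. Loeper, \emph{Uniqueness of the solution to the Vlasov--Poisson system with bounded density}, J. Math. Pures Appl. 86 (2006).
\bibitem{Pf} K. Pfaffelmoser, \emph{Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data}, J. Differential Equations 95 (1992).
\bibitem{Sch} J. Schaeffer, \emph{Global existence of smooth solutions to the Vlasov--Poisson system in three dimensions}, Comm. Partial Differential Equations 16 (1991).
\bibitem{Sharp} \emph{Sharp nonuniqueness for the three-dimensional Vlasov--Poisson system}, preprint, arXiv:2612.09784.
\bibitem{Wu} J. Wu, \emph{Moment propagation for the Vlasov--Poisson system with gyroscopic forces, velocity diffusion, and specular reflection}, arXiv:2610.21745.
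\end{thebibliography}
\end{document}
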